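# Almost global existence for three-dimensional periodic water waves and quasilinear Schrödinger equations on tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** For almost every surface tension, solutions of the three-dimensional periodic gravity–capillary water wave equations with Gevrey data of size $\varepsilon$ exist and remain of size $\varepsilon$ up to time $\varepsilon^{-r}$, for every $r$. The best previous lifespan, proved for Sobolev data, was of order $\varepsilon^{-2}$. The same conclusion holds for quasilinear Hamiltonian Schrödinger equations and for the Euler–Korteweg system, on every flat torus of every dimension. All three results follow from one theorem on Hamiltonian equations with superlinear dispersion.

## 1. Introduction

### 1.1. Known results

On a compact domain small waves do not decay. One therefore asks for *almost global existence*: do data of size $\varepsilon$ give solutions of size $\varepsilon$ up to time $\varepsilon^{-r}$, for every $r$?

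For quasilinear equations on the circle, this was proved for generic parameters by Berti–Delort [BD] for gravity–capillary waves and by Feola–Iandoli [FI] for fully nonlinear Schrödinger equations. Both assume parity and reversibility. Hamiltonian versions followed in [FI2, BMM]. These proofs reduce the equation to constant coefficients by a diffeomorphism of the circle, a step that fails in higher dimension.

In higher dimension, almost global existence is known for semilinear equations [BG, BFG, BFM, BBGI] and for quasilinear Klein–Gordon equations on spheres [De]. For the quasilinear equations considered here, on tori of dimension at least two, the best results I know are the following.

- **Gravity–capillary waves on $\mathbb T^2$.** For almost all parameters, Ionescu–Pusateri [IP] obtained the lifespan $\varepsilon^{-5/3+}$. Feola–Montalto–Murgante [FMM] recently reached $\varepsilon^{-2}$.
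- **Schrödinger equations.** Feola–Grébert–Iandoli [FGI] obtained $\varepsilon^{-4}$ for the cubic equation with a random convolution potential and a quasilinear term vanishing to order seven. Feola–Montalto [FM] obtained $\varepsilon^{-2}$ for quadratic derivative equations on generic tori.
- **Quantum hydrodynamics.** Feola–Iandoli–Murgante [FIM] improved the local time $\varepsilon^{-1}$ by a fixed power on irrational tori.

### 1.2. New results

Let $\mathbb T$ be any flat torus of dimension $d\ge1$, with normalized measure and frequency lattice $\Gamma\subset\mathbb R^d$. Write $u=\sum_{\xi\in\Gamma}u_\xi e^{i\xi\cdot x}$ and $\langle\xi\rangle=1+|\xi|$. For $\rho_0>0$ and $0<\sigma_0\le1$, define the Gevrey norm
$$\|u\|_{G}=\sup_\xi e^{\rho_0|\xi|^{\sigma_0}}|u_\xi|.$$

We say that an equation has **property $(S_r)$** in a Sobolev scale $X^s$ if the following holds.

> There is $s_0$ such that, for all $\rho_0,\sigma_0$ and all $s\ge s_0$, there are $\varepsilon_0,C>0$ with this property. Every datum of Gevrey norm at most $\varepsilon\le\varepsilon_0$ generates a unique solution in $C([-\varepsilon^{-r},\varepsilon^{-r}];X^s)$, and its $X^s$ norm stays below $C\varepsilon$.

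The water wave equations in Zakharov–Craig–Sulem form [Za, CS] are
$$\eta_t=G(\eta)\psi,\qquad \psi_t=-g\eta-\frac{|\nabla\psi|^2}{2}+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}+\kappa\operatorname{div}\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}.\tag{1.1}$$
Here $G(\eta)$ is the Dirichlet–Neumann operator of the fluid domain $\{-h<y<\eta(x)\}$. The elevation $\eta$ has zero mean, and $\psi$ is defined modulo constants. The physical three-dimensional problem is $d=2$.

**Theorem A.** *Fix $\mathbb T$, $g>0$ and $0<h\le\infty$. For almost every $\kappa>0$, system (1.1) has property $(S_r)$ in $H^{s+1/4}\times H^{s-1/4}$ for every $r$.*

Next let $F(u,\nabla u)$ be real valued, real analytic near $0$, and vanishing to order three. Consider
$$iu_t+\Delta u+\mathsf p(D)u=\partial_{\bar u}F-\sum_j\partial_{x_j}\big(\partial_{\bar u_{x_j}}F\big),\qquad \mathsf p(\xi)=\sum_{j=1}^M\frac{\mathsf m_j}{(1+|\xi|^2)^{j+1/2}}.\tag{1.2}$$
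This is the convolution potential of [FI], except that we also allow $M=\infty$. The $\mathsf m_j$ are independent and uniform in $[-l_j,l_j]$, where $l_j>0$ and $\sum l_j<\infty$.

**Theorem B.** *For almost every $(\mathsf m_j)$ and every such $F$, equation (1.2) has property $(S_r)$ in $H^s$ for every integer $1\le r\le M-2$. If $M=\infty$, it has property $(S_r)$ for every $r$.*

This includes cubic quasilinear terms such as $u\,\Delta|u|^2$, which [FGI] leaves open.

The Euler–Korteweg system is $\varrho_t=\delta_\psi H$, $\psi_t=-\delta_\varrho H$, with
$$H=\int\tfrac12\varrho|\nabla\psi|^2+\tfrac12\kappa(\varrho)|\nabla\varrho|^2+\mathcal W(\varrho).$$
Through the Madelung transform it describes quasilinear Schrödinger equations near a plane wave, with no potential. Let $\kappa,\mathcal W$ be analytic near the mean density $\bar\varrho>0$, with $\kappa(\bar\varrho)>0$ and $\mathcal W''(\bar\varrho)>0$.

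**Theorem C.** *If $\mathcal W''(\bar\varrho)/\kappa(\bar\varrho)$ lies outside a null set depending only on $\mathbb T$, the system for $(\varrho-\bar\varrho,\psi)$ has property $(S_r)$ in $H^s\times H^s$ for every $r$.*

No symmetry, randomness or smallness of the high modes beyond Gevrey decay is required of the data. The Gevrey exponent $\sigma_0$ may be arbitrarily small. It is nevertheless a stronger assumption than the finite regularity of [IP, FMM, FGI]. **I do not prove almost global existence for data that are only in $H^s$.**

### 1.3. Method

We treat three frequency ranges.

1. **Below $\varepsilon^{-\delta}$** we use a finite-dimensional Birkhoff normal form, as in [BG, BFG, BBGI].
2. **Between $\varepsilon^{-\delta}$ and a large power $\Lambda$ of $1/\varepsilon$** we construct a frequency cut-off that almost commutes with the paralinearized flow. Exponentiating it shows that the amplitude entering frequency $\lambda$ from distant frequencies is damped by a factor $e^{-c\lambda^\sigma}$.
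3. **Above $\Lambda$** we use only the crude growth bound $e^{Ct}$. The exponential smallness from the second range beats it.

The second step replaces the reduction to constant coefficients. Its geometry comes from Nekhoroshev [Ne] and Bourgain [Bo]. Similar ideas were used in [BLM, BL] for linear perturbations of order lower than the dispersion. The exponential weight is in the spirit of Combes–Thomas [CT].

## 2. A general theorem

Let $\mathcal M$ be $\Gamma$ or $\Gamma\setminus\{0\}$, and let $u$ have Fourier support in $\mathcal M$. Put $U=(u,\bar u)$, so that $U_\xi=(u_\xi,\overline{u_{-\xi}})\in\mathbb C^2$, and let $E=\operatorname{diag}(1,-1)$. We write $\|\cdot\|_s$ for the $H^s$ norm and $|U|_s=\sum\langle\xi\rangle^s|U_\xi|$.

Consider operator-valued power series
$$\mathcal A(U)e^{i\zeta\cdot x}=\sum_{p\ge0}\ \sum_{\mathbf k\in\Gamma^p}a_p(\zeta;\mathbf k)[U_{k_1},\dots,U_{k_p}]\,e^{i(\zeta+k_1+\dots+k_p)\cdot x},$$
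where each $a_p(\zeta;\mathbf k)$ is $p$-linear on $\mathbb C^2$.

**Definition.** We write $\mathcal A\in\mathcal P^n$ if there are $C_0\ge1$ and $\mu\ge0$ with the following property. Each $a_p(\cdot\,;\mathbf k)$ is defined on $\Gamma\cup\mathcal O_{\mathbf k}$, where
$$\mathcal O_{\mathbf k}=\Big\{\zeta\in\mathbb C^d:\ |\operatorname{Re}\zeta|>C_0\Big(1+|\operatorname{Im}\zeta|+\sum|k_i|\Big)\Big\}.$$
It is holomorphic on $\mathcal O_{\mathbf k}$, and on $\Gamma\cup\mathcal O_{\mathbf k}$ it satisfies
$$|a_p(\zeta;\mathbf k)|\le C_0^{p+1}\langle\zeta\rangle^n\prod\langle k_i\rangle^\mu .$$

Let
$$H=\sum_{\xi\in\mathcal M}\omega(\xi)|u_\xi|^2+\sum_{n\ge3}H_n(U),$$
where $\omega$ is real and even, and each $H_n$ is a real, translation-invariant, homogeneous polynomial of degree $n$. Hamilton's equation $i\dot u_\xi=\partial H/\partial\bar u_\xi$ reads
$$\dot U=X(U):=-iE\nabla H(U),\qquad \nabla H=(\partial_{\bar u}H,\partial_uH).\tag{2.1}$$
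The differential $H''(U)$ of $\nabla H$ is a formally self-adjoint $2\times2$ matrix of operators, and $H''(0)=\omega(D)\,\mathrm{Id}$. We make three assumptions.

**(H1)** The entries of $H''$ lie in $\mathcal P^m$ for some $m>1$. The difference $\operatorname{tr}(EH'')$ of its diagonal entries lies in $\mathcal P^{m-2\beta}$, where $0<2\beta\le\min(1,m-1)$.

**(H2)** For large real $\xi$, the extension of $\omega$ given by (H1) is a real radial function $\Omega(|\xi|)$, with $\Omega'(\rho)\ge c\rho^{m-1}$ for some $c>0$.

**(NR$_n$)** There are $c,\tau>0$ and a partition of $\mathcal M$ into *shells*, on each of which $|\xi|$ varies by at most $2$, with the following property. For $j\le n$, any $\xi_1,\dots,\xi_j\in\mathcal M$ and any signs attached to them, either the signs sum to zero within every shell, or
$$\Big|\sum\pm\,\omega(\xi_i)\Big|\ge c\,\big(\max\langle\xi_i\rangle\big)^{-\tau}.$$

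For a shell $\mathcal C$, put $J_{\mathcal C}(u)=\sum_{\xi\in\mathcal C}|u_\xi|^2$ and $\langle\mathcal C\rangle=\max_{\xi\in\mathcal C}\langle\xi\rangle$.

**Theorem 1.** *Let $r\ge1$ be an integer. Under (H1), (H2) and (NR$_{r+2}$), equation (2.1) has property $(S_r)$ in $H^s$. Moreover, for $|t|\le\varepsilon^{-r}$,*
$$\sum_{\mathcal C}\langle\mathcal C\rangle^{2s}\,|J_{\mathcal C}(u(t))-J_{\mathcal C}(u(0))|\le C\varepsilon^{5/2}.\tag{2.2}$$

Sections 3–6 prove this theorem. We treat $t\ge0$; negative times are handled identically.

## 3. Crude energy estimates

From now on $a_p$ denotes the matrix coefficients of $H''$, symmetrized in the $p$ arguments. Let $C_0,\mu$ be constants for which the bounds of (H1) hold in matrix norm, and put $\mu_1=\mu+2m$.

The symmetric coefficient of the degree $n$ part of $X$ is
$$X_n(\xi_1,\dots,\xi_n)=-\tfrac in E\,a_{n-1}(\xi_1;\xi_2,\dots,\xi_n).$$
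Hence, for every ordering of the input frequencies,
$$|X_n(\xi_1,\dots,\xi_n)|\le C_0^n\langle\xi_1\rangle^m\prod_{i\ge2}\langle\xi_i\rangle^\mu.\tag{3.1}$$
In particular $|X(U)|_{\mu+m}\le C|U|_{\mu_1}$ when $|U|_{\mu_1}$ is small.

**Lemma 2.** *Let $V_0(t),V_1(t)$ have the form $(v,\bar v)$, with $|V_i|_{\mu+m}+|\dot V_i|_{\mu+m}$ small. Put $\mathsf A=\int_0^1H''(V_0+\theta(V_1-V_0))\,d\theta$, and let $P$ be the projection onto a set of Fourier modes. If $W=PW\in C^1_tH^m$ solves $\dot W=-iEP\mathsf AW+F$, then*
$$\|W(t)\|_{m/2}\le Ce^{Ct}\|W(0)\|_{m/2}+C\int_0^te^{C(t-t')}\|F(t')\|_{m/2}\,dt',$$
*with $C$ independent of $P$.*

*Proof.* By (H1) and the inequalities of Peetre and Young, $\mathsf A-\omega(D)$ and $\dot{\mathsf A}$ are small as operators $H^{m/2}\to H^{-m/2}$. By (H2), for a large constant $C_1$,
$$\langle\mathsf AW,W\rangle+C_1\|W\|_{-m/2}^2\asymp\|W\|_{m/2}^2.$$
Differentiate the left side. The term $\operatorname{Re}\langle\mathsf AW,-iEP\mathsf AW\rangle$ vanishes because $EP$ is self-adjoint. All other terms are bounded by $C\|W\|_{m/2}(\|W\|_{m/2}+\|F\|_{m/2})$. Gronwall's lemma concludes. ∎

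A *Galerkin solution* is a solution of the ODE $\dot U=P_{\le\Lambda'}X(U)$ with $U=P_{\le\Lambda'}U$, where $P_{\le\Lambda'}$ projects onto $|\xi|\le\Lambda'$.

**Lemma 3.** *Fix $s\ge0$ and $j\ge1$. If a Galerkin solution satisfies $|U|_{\mu_1}\le\epsilon$ on $[0,t]$, with $\epsilon$ small depending on $s,j$, then uniformly in $\Lambda'$,*
$$\|U(t)\|_s\le Ce^{Ct}\big(\|U(0)\|_{s+2m}+\epsilon\big),\qquad\|\partial_t^jU\|_s\le C\|U\|_{s+jm}.$$

*Proof.* We use the classical device of differentiating in time. In this proof $X$ denotes the truncated field, which still satisfies (3.1).

For $a\ge0$, let $\mathcal V^a$ consist of the translation-invariant power series vector fields, vanishing at $0$, whose coefficients of degree $n$ are bounded by
$$C^n\langle\xi_*\rangle^a\prod_{i\ne *}\langle\xi_i\rangle^{\mu+m},$$
where $\xi_*$ is a largest input. By Young's inequality, the nonlinear part of such a field has $H^s$ norm at most $C|U|_{\mu_1}\|U\|_{s+a}$ when $|U|_{\mu_1}$ is small.

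We need two rules.

(a) *If $Y\in\mathcal V^a$ and $Z\in\mathcal V^b$, then $dY[Z]\in\mathcal V^{a+b}$.* The bound for $Y$ is nondecreasing in each $\langle\xi_i\rangle$. The output frequency of a monomial of $Z$ of degree $q$ is at most $q$ times its largest input $z$. So we may replace that output frequency by $z$, at the cost of a factor $C^q$. The remaining factor $\langle z\rangle^b$ is at most $\langle\xi_*\rangle^b$.

(b) *If $Z\in\mathcal V^b$ and $b\ge m$, then $d^2X[X,Z]\in\mathcal V^{m+b}$.* Argue in the same way, using (3.1) for the outer $X$. If $x$ and $z$ are the largest inputs of the two inserted monomials, the remaining factor is
$$\langle x\rangle^m\langle z\rangle^b\le\langle\xi_*\rangle^b\min(\langle x\rangle,\langle z\rangle)^m.$$
The minimum falls on an input other than the distinguished largest one. That input so far carries only the exponent $\mu$, so the claim follows.

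Put $Y_1=X$ and $Y_{j+1}=dY_j[X]$. Then $\partial_t^jU=Y_j(U)$ and $Y_j\in\mathcal V^{jm}$, which gives the second estimate. The linear part of $Y_j$ is $(-iE\omega(D))^j$, so
$$\|Y_j(U)\|_{m/2}+\|U\|_0\asymp\|U\|_{jm+m/2}.$$
The fields $Z_j=Y_{j+1}-dX[Y_j]$ satisfy $Z_1=0$ and $Z_{j+1}=dZ_j[X]+d^2X[X,Y_j]$. Hence $Z_j\in\mathcal V^{jm}$.

Thus $W=\partial_t^jU$ solves $\dot W=dX(U)W+Z_j(U)$, with $\|Z_j(U)\|_{m/2}\le C(\|W\|_{m/2}+\epsilon)$. Choose $j$ with $s\le jm+m/2\le s+2m$, and apply Lemma 2 and Gronwall's lemma. ∎

## 4. The bootstrap and the low frequencies

Put $c_1=1/(100C_0)$. Fix $\sigma>0$ such that
$$\sigma<\sigma_0,\qquad\sigma\le\beta/4,\qquad c_1^\sigma\ge0.99.\tag{4.1}$$
In particular $3^{-\sigma}\ge0.99$. With $\delta\in(0,1)$ to be fixed in Proposition 5, set
$$T=\varepsilon^{-r},\qquad N=\varepsilon^{-\delta},\qquad\Lambda=\varepsilon^{-(r+1)/\sigma}.$$
Thus $T=\varepsilon\Lambda^\sigma$. Define
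$$\phi(\xi)=\min(|\xi|,\Lambda)^\sigma,\qquad\|U\|_*=\sum_\xi\langle\xi\rangle^{\mu_1}e^{\phi(\xi)}|U_\xi|.$$
The function $\phi$ is subadditive.

Let $u^{\rm in}$ be the datum, with $\|u^{\rm in}\|_G\le\varepsilon$, and let $\mathcal C(\xi)$ be the shell containing $\xi$. Since $\sigma<\sigma_0$, there is $C_*$, independent of the datum and of $\varepsilon$, such that
$$2\sum_\xi\langle\xi\rangle^{\mu_1}e^{|\xi|^\sigma}J_{\mathcal C(\xi)}(u^{\rm in})^{1/2}\le C_*\varepsilon.\tag{4.2}$$

Let $U$ be the Galerkin solution with datum $P_{\le\Lambda'}u^{\rm in}$, where $\Lambda'\ge10\Lambda$. Then $\|U(0)\|_*\le C_*\varepsilon$. We assume
$$\|U(t)\|_*\le2C_*\varepsilon\quad\text{for }0\le t\le T',\qquad\text{where }T'\le T,\tag{B}$$
and we shall prove that in fact $\|U(t)\|_*\le\frac32C_*\varepsilon$ on this interval.

**Conventions.** Constants may depend on the equation, on $\rho_0,\sigma_0,r$, and on the orders of differentiation and accuracy in the estimate at hand. They never depend on $\varepsilon$, the datum, $\Lambda'$, $T'$, $t$, or the frequency $\lambda$ introduced below. Each estimate is asserted for $\varepsilon$ below a threshold with the same dependence, and only finitely many estimates are used. A quantity is *negligible* if it is $O(\varepsilon^n)$ for every $n$.

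**Lemma 4.** *Under (B), $\|\partial_t^jU\|_s\le C\varepsilon$ for all $j,s\ge0$.*

*Proof.* For the modes $|\xi|\le\Lambda$, the case $j=0$ follows directly from (B). For the others, Lemma 3 gives
$$\|P_{>\Lambda}U\|_s^2\le\|P_{>\Lambda}U\|_0\|U\|_{2s}\le C\varepsilon^2e^{-\Lambda^\sigma+CT}\le C\varepsilon^2.$$
The second estimate of Lemma 3 then covers $j\ge1$. ∎

**Proposition 5.** *If $\delta$ is small enough, then under (B), for $|\xi|\le N$ and $\mathcal C=\mathcal C(\xi)$,*
$$\big|J_{\mathcal C}(u(t))^{1/2}-J_{\mathcal C}(u(0))^{1/2}\big|\le\varepsilon^{3/2}N^{-d-\mu_1}e^{-|\xi|^\sigma}.$$

*Proof.* Put $n=r+2$. In this proof the exponents $C$ do not depend on $\delta$.

Let $\mathcal Z$ be the union of the shells that meet $\{|\zeta|\le2N\}$. Let $y=(u_\zeta)_{\zeta\in\mathcal Z}$, with norm
$$|y|=\sum e^{\min(|\zeta|,N)^\sigma}|y_\zeta|\le2C_*\varepsilon.$$
Let $H^{\mathcal Z}$ be the Taylor polynomial of $H$ of degree $n$, restricted to these modes. By (3.1) and (B), the monomials of $X$ of degree at least $n$ contribute $O(\varepsilon^n)$ to $|\dot y|$. Those with an input outside $\mathcal Z$ contribute $O(e^{N^\sigma-(2N)^\sigma})$, which is negligible. Therefore
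$$\dot y=X_{H^{\mathcal Z}}(y)+O(\varepsilon^n).$$

The weight in $|y|$ is submultiplicative. So a translation-invariant Hamiltonian of degree $j\le n$ on these modes, with coefficients $O(N^C)$, has a vector field bounded by $N^{C'}|y|^{j-1}$. Such Hamiltonians are stable under Poisson brackets.

For $j=3,\dots,n$ we perform the usual Birkhoff step. Take the monomials of degree $j$ whose signs do not cancel in every shell, divide them by their small divisors, and compose with the time-one flow of the resulting real Hamiltonian. By (NR$_n$), its coefficients are $O(N^C)$.

This yields a symplectic map $y\mapsto v$, analytic in $(y,\bar y)$ on a complex ball of radius $N^{-C}$. Its differential is bounded by $2$, and $|v-y|\le N^C|y|^2$. The transformed Hamiltonian is a polynomial $Z$ that commutes with every $J_{\mathcal C}$, plus a remainder of order $n+1$. By Cauchy's estimates, the vector field of the remainder is $O(N^C|v|^n)$.

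For small $\delta$ the solution stays in this ball, and $\dot v=X_Z(v)+O(N^C\varepsilon^n)$. On $\mathcal C$ the weight is at least $e^{|\xi|^\sigma-2}$. Hence the quantity to be estimated is at most
$$N^C(\varepsilon^2+T\varepsilon^n)e^{-|\xi|^\sigma}=2N^C\varepsilon^2e^{-|\xi|^\sigma}.$$
It remains to take $\delta$ small. ∎

## 5. An almost conserved frequency cut-off

Fix $\lambda\in[N,\Lambda]$ and put
$$K=|\log\varepsilon|^{2/\sigma},\qquad\nu=\max(\varepsilon,\lambda^{-\beta}).$$
Thus $e^{-K^\sigma}$ is negligible, and $\nu$ is at most a fixed positive power of $\varepsilon$. Every power of $K$ is smaller than every positive power of $\lambda$ or of $1/\varepsilon$.

### 5.1. Symbols

A *symbol* is a family $a=(a_k(t,\xi))_{k\in\Gamma}$ of $2\times2$ matrices, with $\xi\in\mathbb R^d$. Its Weyl quantization on $\ell^2(\Gamma;\mathbb C^2)$ is
$$(\operatorname{Op}(a)W)_\xi=\sum_\zeta a_{\xi-\zeta}\Big(\frac{\xi+\zeta}2\Big)W_\zeta.$$
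Products and adjoints of symbols always mean
$$(ab)_k(\xi)=\sum_{k'+k''=k}a_{k'}(\xi+k''/2)\,b_{k''}(\xi-k'/2),\qquad(a^*)_k=(a_{-k})^*.$$
They correspond exactly to products and adjoints of operators. A function of $\xi$ is regarded as a symbol with only a $k=0$ component. A symbol is *scalar* if its values are multiples of the identity.

Write $a_k(\xi)=\int\hat a_k(y)e^{iy\cdot\xi}dy$. Then
$$\operatorname{Op}(a)=\sum_k\int\hat a_k(y)\,\mathsf T_{k,y}\,dy,$$
where the $\mathsf T_{k,y}$ are unitary and satisfy
$$\mathsf T_{k,y}\mathsf T_{k',y'}=e^{i(y\cdot k'-y'\cdot k)/2}\,\mathsf T_{k+k',y+y'}.\tag{5.1}$$
For $j=0,1,2$, define
$$[a]_j=\sum_k\int|\hat a_k(y)|\,e^{jw(k,y)}dy,\qquad w(k,y)=\tfrac12\lambda^\sigma\min\big(1,|k|/\lambda+|y|\big).$$
These norms are submultiplicative. Moreover $\|\operatorname{Op}(a)\|\le[a]_0$ and $[a]_1^2\le[a]_0[a]_2$.

Let $\mathcal S$ be the algebra of symbols that vanish for $|k|>CK$, for some $C$, and satisfy
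$$|\partial_t^j\partial_\xi^\alpha a_k|\le K^{C_{j,\alpha}}\lambda^{-|\alpha|}\quad\text{for all }j,\alpha.$$
Let $\mathcal S_0$ be the ideal of those supported in $\lambda/4-CK\le|\xi|\le4\lambda+CK$, for some $C$. For $a\in\mathcal S_0$, integration by parts gives
$$|\hat a_k(y)|\le K^{C_n}\lambda^d\langle\lambda y\rangle^{-n}\quad\text{for all }n.\tag{5.2}$$

If $a\in\mathcal S_0$ and $b\in\mathcal S$, dropping the shifts in the product formula changes $ab$ and $ba$ by elements of $\lambda^{-1}\mathcal S_0$. Hence $\operatorname{tr}[a,b]\in\lambda^{-1}\mathcal S_0$. Also $[a,b]\in\lambda^{-1}\mathcal S_0$ if one factor is scalar or both are diagonal.

### 5.2. The paralinearized generator

Choose real radial cut-offs $\chi_1,\chi_2$ of Gevrey class $2$ as follows:

- $\chi_1=1$ for $\frac13\le|\xi|\le3$, with support in $\frac14\le|\xi|\le4$;
- $\chi_2=1$ for $\frac15\le|\xi|\le5$, with support in $\frac16\le|\xi|\le6$.

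Put
$$A_k(t,\xi)=\chi_1(\xi/\lambda)\sum_{p\ge1}\ \sum_{\substack{k_1+\dots+k_p=k\\ \sum|k_i|\le c_1\lambda}}a_p(\xi-k/2;\mathbf k)[U_{k_1}(t),\dots,U_{k_p}(t)].$$
The operator $\operatorname{Op}(A)$ is self-adjoint, because $H''$ is and the restriction on $\mathbf k$ is invariant under $\mathbf k\mapsto-\mathbf k$. We replace $A$ by $(A+A^*)/2$, which does not change the operator. Define
$$\omega_0=\lambda^{-m}\chi_2(\xi/\lambda)\,\omega(\xi),\qquad L=E(\lambda^m\omega_0+A).$$

By (H1), (B) and Cauchy's estimates on balls of radius $c_1\lambda$,
$$|\partial_\xi^\alpha L_k|\le C^{|\alpha|+1}(\alpha!)^2\lambda^{m-|\alpha|}\mathfrak a_k,\qquad\text{where }\sum_ke^{|k|^\sigma}\mathfrak a_k\le C.$$
Hence $|\hat L_k(y)|\le C\lambda^{m+d}\mathfrak a_k\,e^{-c|\lambda y|^{1/2}}$. Let $L^\flat$ be the part of $L$ with $|k|\le K$. Since $2w\le|k|^\sigma+|\lambda y|^\sigma$ and $\sigma<1/2$, we obtain
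$$[L]_2\le C\lambda^m,\qquad[L-L^\flat]_0\text{ is negligible}.\tag{5.3}$$
By (H1) and Lemma 4,
$$\lambda^{-m}L^\flat=E(\omega_0+a),\qquad a=a^*\in\nu\mathcal S_0,\qquad\operatorname{tr}(Ea)\in\lambda^{-2\beta}\mathcal S_0.\tag{5.4}$$

### 5.3. A function that is constant along resonances

**Lemma 6.** *There is $c=c(\Gamma)$ with the following property. For large $\mathsf K$ and $\gamma=\mathsf K^{-c}$, there is a real function $I\in C^\infty(\mathbb R^d)$ such that:*

1. *$\|I-|\xi|^2\|_{C^1}\le C/\mathsf K$, and $\|I-|\xi|^2\|_{C^j}\le\mathsf K^{C_j}$ for all $j$.*
2. *$I(\xi)=I(\xi')$ whenever $\xi-\xi'\in\mathbb Rk$ and $|k\cdot\xi|,|k\cdot\xi'|<\gamma/2$ for some $k\in\Gamma$ with $0<|k|\le\mathsf K$.*

*Proof.* For now let $\gamma>0$ be arbitrary. For $k\in\Gamma$ with $0<|k|\le\mathsf K$, a *step* with direction $k$ is a pair $\xi,\xi'$ such that $\xi-\xi'\in\mathbb Rk$ and $|k\cdot\xi|,|k\cdot\xi'|<\gamma$. A step has length at most $C\gamma$.

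Consider a finite path of steps. Let $V$ be the span of its directions, $\pi_V$ the orthogonal projection onto $V$, and $j=\dim V$. We claim that every vertex $\xi$ satisfies
$$|\pi_V\xi|\le\mathsf K^{n_j}\gamma,\tag{5.5}$$
for constants $n_0\le\dots\le n_d$ depending only on $\Gamma$. Since $\xi-\pi_V\xi$ is constant along the path, (5.5) bounds the diameter of the path by $2\mathsf K^{n_j}\gamma$.

We argue by induction on $j$, the case $j=0$ being trivial. Starting from the vertex $\xi$, grow a subpath one step at a time, at either end, until its directions span $V$. Before the last step their span has dimension less than $j$. So this subpath has diameter at most $D=(2\mathsf K^{n_{j-1}}+C)\gamma$.

Among its directions there is a basis $k_1,\dots,k_j$ of $V$, and $|k_i\cdot\xi|\le\gamma+\mathsf KD$. The Gram determinant of this basis is bounded below in terms of $\Gamma$, because $k_1\wedge\dots\wedge k_j$ is a nonzero element of the lattice $\bigwedge^j\Gamma$. Cramer's rule now gives (5.5).

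Let $I_0(\xi)$ be the infimum of $|\xi'|^2$ over all $\xi'$ joined to $\xi$ by a path, including $\xi'=\xi$. This function takes the same value at both ends of any step. It is upper semicontinuous, because small translates of a path are paths. By (5.5),
$$|I_0(\xi)-|\xi|^2|\le\mathsf K^{2n_d}\gamma^2.$$

Let $I$ be the convolution of $I_0$ with an even mollifier supported in the ball of radius $\gamma/(2\mathsf K)$. Translates of the pair in assertion 2 by vectors in this ball are steps, so assertion 2 holds. Also
$$|\partial^\alpha(I-|\xi|^2)|\le C_\alpha\mathsf K^{2n_d}\gamma^2(\mathsf K/\gamma)^{|\alpha|}.$$
Taking $\gamma=\mathsf K^{-2n_d-2}$ gives assertion 1. ∎

Apply the lemma with $\mathsf K=K^2$. Fix $\chi\in C_c^\infty((\frac12,\frac32))$ with $0\le\chi\le1$, $\chi(1)=1$ and $|\chi'|\le3$. The scalar symbol $f(\xi)=\chi(I(\xi/\lambda))$ belongs to $\mathcal S_0$ and satisfies
$$\begin{gathered}0\le f\le1,\qquad|\nabla f|\le9/\lambda,\qquad f=1-o(1)\ \text{ on }|\xi|=\lambda,\\ \operatorname{supp}f\subset\{0.6\lambda\le|\xi|\le1.4\lambda\}.\end{gathered}\tag{5.6}$$
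It is essential that the gradient bound contains no power of $K$.

### 5.4. The normal form

**Proposition 7.** *For every $n$ there are symbols $b\in f+\nu\mathcal S_0$ and $q=q^*\in1+\nu\mathcal S_0$ such that*
$$\big[\partial_tb+i(Lb-bL)\big]_0+\big[\partial_tq+i(L^*q-qL)\big]_0\le\varepsilon^n.\tag{5.7}$$
*Moreover, $b$ is the sum of a scalar element of $\mathcal S_0$ and an element of $\lambda^{-\beta}\mathcal S_0$.*

*Proof.* Choose a fixed $R$ with $\lambda^m\nu^R\le\varepsilon^{n+1}$. We compute modulo the ideal $\nu^R\mathcal S_0$, so all exponential series below are finite sums. For $\ell\in\mathcal S$, put
$$\mathcal D_\ell=\lambda^{-m}\partial_t+i[\ell,\cdot\,].$$
We start from $\ell_0=\lambda^{-m}L^\flat$.

*Step 1: diagonalization.* For invertible $\Theta$, put
$$\ell^\Theta=\Theta\ell\Theta^{-1}+i\lambda^{-m}\dot\Theta\Theta^{-1}.$$
Then $\mathcal D_{\ell^\Theta}(\Theta c\Theta^{-1})=\Theta(\mathcal D_\ell c)\Theta^{-1}$ for every symbol $c$.

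Suppose that $\ell=E(\omega_0+a)$ has the properties in (5.4), and that the off-diagonal part $a^{\rm off}$ lies in $\nu^j\mathcal S_0$, with $j\ge1$. Define
$$s_k(\xi)=\frac{a_k^{\rm off}(\xi)}{\omega_0(\xi+k/2)+\omega_0(\xi-k/2)}.$$
By (H2), the denominator is bounded below on the support of the numerator. So $s\in\nu^j\mathcal S_0$, and $s$ is self-adjoint and off-diagonal.

Since $[s,E\omega_0]=-Ea^{\rm off}$, the choice $\Theta=e^s$ gives
$$\ell^\Theta\in E(\omega_0+a-a^{\rm off})+\nu^{j+1}\mathcal S_0.$$
Since $s$ anticommutes with $E$, we have $\Theta^*E\Theta=E$. Hence $E\ell^\Theta$ is still self-adjoint. The trace of $\ell$ changes by traces of commutators and by an element of $\lambda^{-m}\mathcal S_0$, so it stays in $\lambda^{-2\beta}\mathcal S_0$.

Iterating, we obtain $\Theta\in1+\nu\mathcal S_0$ such that $\ell_1=\ell_0^\Theta$ is diagonal and satisfies (5.4). In particular $\ell_1^*=\ell_1$. For $q=\Theta^*\Theta$ this gives
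$$\lambda^{-m}\dot q+i(\ell_0^*q-q\ell_0)=i\Theta^*(\ell_1^*-\ell_1)\Theta=0.\tag{5.8}$$

*Step 2: removal of nonresonant terms.* Let $\mathfrak g$ be the space of diagonal symbols of the form $a'+\lambda^{-\beta}a''$, where $a',a''\in\mathcal S_0$ and $a'$ is scalar. Since $\lambda^{-2\beta}\le\nu\lambda^{-\beta}$, the trace condition gives $\ell_1\in E(\omega_0+\nu\mathfrak g)$.

For $g\in\mathfrak g$, put $\delta_g=i\lambda[g,\cdot\,]$. This is a derivation of the diagonal symbols in $\mathcal S$, with values in $\mathcal S_0$. It maps both $\mathfrak g$ and $\omega_0$ into $\mathfrak g$. If $g\in\nu\mathfrak g$, it is nilpotent modulo $\nu^R\mathcal S_0$. The formula for the derivative of an exponential then gives, on diagonal symbols,
$$\mathcal D_{\ell^g}\,e^{\delta_g}=e^{\delta_g}\,\mathcal D_\ell,\qquad\ell^g=e^{\delta_g}\ell-\lambda^{1-m}\sum_{j\ge0}\frac{\delta_g^j\dot g}{(j+1)!}.\tag{5.9}$$

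Call a symbol $z$ *resonant* if each $z_k$ is supported in $|k\cdot\xi|\le\gamma\lambda/4$. Suppose that
$$\ell=E(\omega_0+z+p),\qquad z\in\nu\mathfrak g\text{ resonant},\qquad p\in\nu^j\mathfrak g.$$
Write $\omega(\xi)=\tilde\Omega(|\xi|^2)$ for large $\xi$. On the support of $p_k$,
$$\lambda\big(\omega_0(\xi+k/2)-\omega_0(\xi-k/2)\big)=d_k(\xi)\,\frac{k\cdot\xi}\lambda,$$
where
$$d_k(\xi)=\lambda^{2-m}\int_{-1}^1\tilde\Omega'\big(|\xi|^2+|k|^2/4+\theta\,k\cdot\xi\big)\,d\theta.$$
By (H2) and Cauchy's estimates, $d_k\ge c>0$ and $|\partial^\alpha d_k|\le C_\alpha\lambda^{-|\alpha|}$.

Take $\chi_3\in C_c^\infty((-\frac14,\frac14))$ equal to $1$ near $0$, and set
$$z'_k=\chi_3\Big(\frac{k\cdot\xi}{\gamma\lambda}\Big)p_k,\qquad g_k=\frac{p_k-z'_k}{i\,d_k\,(k\cdot\xi)/\lambda},$$
with $g_k=0$ where the numerator vanishes. Since $1/\gamma$ is a power of $K$, both $z'$ and $g$ lie in $\nu^j\mathfrak g$. By construction $z'$ is resonant and $\delta_g\omega_0+p=z'$.

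All other terms in (5.9) lie in $\nu^{j+1}E\mathfrak g$. For those containing $\dot g$, this uses $\lambda^{1-m}\le\nu\lambda^{-\beta}$, which is where $m>1$ matters. Thus
$$\ell^g\in E\big(\omega_0+z+z'+\nu^{j+1}\mathfrak g\big).$$
After finitely many steps, with generators $g^{(1)},\dots,g^{(R-1)}$, we reach $\ell_2=E(\omega_0+z)$ with $z$ resonant.

*Step 3: the conserved symbol.* We have
$$[f,z]_k=\big(f(\xi+k/2)-f(\xi-k/2)\big)z_k.$$
On the support of $z_k$ we have $|k|\le CK\le K^2$ and $|k\cdot(\xi\pm k/2)|/\lambda<\gamma/2$. Lemma 6 therefore gives $[f,z]=0$, so $\mathcal D_{\ell_2}f=0$.

Undo the transformations by setting
$$b'=e^{-\delta_{g^{(1)}}}\cdots e^{-\delta_{g^{(R-1)}}}f\in f+\nu\mathfrak g,\qquad b=\Theta^{-1}b'\Theta=b'+\Theta^{-1}[b',\Theta].$$
Then $\mathcal D_{\ell_0}b=0$. Since $[b',\Theta]\in\nu\lambda^{-\beta}\mathcal S_0$, the symbol $b$ has the stated structure.

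This identity and (5.8) hold modulo $\nu^R\mathcal S_0$. Multiplying them by $\lambda^m$ and using (5.2) and (5.3) gives (5.7). ∎

## 6. Exponential estimates and the proof of Theorem 1

### 6.1. Exponentiating the cut-off

Call an operator *slow* if its symbol has the form $a'+a''$, where:

- $a'$ is scalar and $[a']_0\le\lambda^{\beta/3}$;
- $[a'']_0\le\lambda^{-2\beta/3}$;
- $\hat a'$ and $\hat a''$ are supported in the box $\{|k|\le K^2,\ |y|\le\lambda^{-1/2}\}$.

**Lemma 8.** *If $\Phi$ and $\Psi$ are slow, then for $0\le\theta\le1$,*
$$\|e^{\theta\Phi}e^{-\theta\Psi}\|\le e^{\|\Phi-\Psi\|+1}.$$

*Proof.* Let $c^{(j)}$ be the symbol of $\operatorname{ad}_\Phi^j\Psi$. The Fourier transform of $c^{(j-1)}$ is supported in $j$ times the box. By (5.1), commuting it with the scalar part of $\Phi$ gains a factor $|y\cdot k'-y'\cdot k|\le2jK^2\lambda^{-1/2}$. Since $\beta\le1/2$,
$$[c^{(j)}]_0\le\big(2jK^2\lambda^{\beta/3-1/2}+2\lambda^{-2\beta/3}\big)[c^{(j-1)}]_0\le j\lambda^{-\beta/2}[c^{(j-1)}]_0.$$
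Summing the Lie series gives
$$\|e^{\theta\Phi}\Psi e^{-\theta\Phi}-\Psi\|\le4\lambda^{\beta/3-\beta/2}\le1.$$
The operator $Z(\theta)=e^{\theta\Phi}e^{-\theta\Psi}$ solves $Z'=(\Phi-e^{\theta\Phi}\Psi e^{-\theta\Phi})Z$. Gronwall's lemma concludes. ∎

Take $b$ and $q$ from Proposition 7, with $n$ large, to be fixed below. Let $\tilde b$ and $\tilde f$ be obtained by restricting $\hat b$ and $\hat f$ to $|y|\le\lambda^{-1/2}$. By (5.2), this changes $b$, $\partial_tb$ and $f$ negligibly in $[\cdot]_0$. Put
$$B=\lambda^\sigma/20,\qquad\Phi=B\operatorname{Op}(\tilde b).$$
Since $\sigma\le\beta/4$, both $\Phi$ and the Fourier multiplier $B\tilde f(D)$ are slow. Their difference has norm at most $B\nu K^C=o(B)$. Lemma 8 therefore gives
$$\|e^\Phi e^{-Bf(D)}\|+\|e^{Bf(D)}e^{-\Phi}\|\le e^{o(B)}.\tag{6.1}$$

**Lemma 9.** *For $0\le\theta\le1$ and every symbol $c$,*
$$\|e^{\theta\Phi}\operatorname{Op}(c)e^{-\theta\Phi}\|\le C[c]_1.$$

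*Proof.* Expand $\hat c_k(y)$ in the identity and the Pauli matrices. It then suffices to bound the conjugate of $\mathsf G=\mathsf u\mathsf T_{k,y}$ by $Ce^{w(k,y)}$, where $\mathsf u$ is a constant unitary matrix.

The operator $\Psi=\mathsf G\Phi\mathsf G^{-1}$ is slow. Conjugation by $\mathsf u$ changes $\Phi$ by $o(1)$ in norm, because $\Phi$ is scalar up to $o(1)$.

Conjugation by $\mathsf T_{k,y}$ sends a symbol $a_l(\xi)$ to $e^{iy\cdot l}a_l(\xi-k)$. By (5.6), it changes $f(D)$ by at most $\min(1,9|k|/\lambda)$. By (5.2), it changes $\operatorname{Op}(b-f)$ by at most $\nu K^C\min(1,|k|/\lambda+|y|)$. Hence
$$\|\Phi-\Psi\|\le10B\min(1,|k|/\lambda+|y|)+1=w(k,y)+1.$$
Now write $e^{\theta\Phi}\mathsf Ge^{-\theta\Phi}=e^{\theta\Phi}e^{-\theta\Psi}\mathsf G$ and apply Lemma 8. ∎

**Proposition 10.** *If $\dot W=-i\operatorname{Op}(L)W+F$ on $[0,T']$, then*
$$\|e^{Bf(D)}W(t)\|_0\le e^{o(B)}\Big(\|e^{Bf(D)}W(0)\|_0+\sup_{[0,T']}\|e^{Bf(D)}F\|_0\Big).$$

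*Proof.* Put $c=\partial_t\tilde b+i[L,\tilde b]$. By (5.7) and (5.3), $[c]_0\le2\varepsilon^n$. Since $w\le1$ on the Fourier support of $\tilde b$, (5.3) also gives $[c]_2\le\lambda^mK^C$. Recall that $\lambda\le\Lambda$ and $[c]_1^2\le[c]_0[c]_2$. We may therefore fix $n\ge r$ so large that $B[c]_1\le\varepsilon^r$.

The function $Y=e^\Phi W$ solves
$$\dot Y=-i\operatorname{Op}(L)Y+\mathcal EY+e^\Phi F,\qquad\mathcal E=B\int_0^1e^{\theta\Phi}\operatorname{Op}(c)e^{-\theta\Phi}d\theta.$$
By Lemma 9, $\|\mathcal E\|\le C\varepsilon^r$.

The operator $Q=\operatorname{Op}(q)$ satisfies $\frac12\le Q\le2$. By (5.7),
$$\frac d{dt}\langle QY,Y\rangle\le C\varepsilon^r\|Y\|_0^2+C\|Y\|_0\|e^\Phi F\|_0.$$
Since $T'\le\varepsilon^{-r}$, it follows that $\|Y(t)\|_0\le C\|Y(0)\|_0+CT\sup\|e^\Phi F\|_0$. Finally, $T=e^{o(B)}$ because $\lambda\ge\varepsilon^{-\delta}$. Apply (6.1). ∎

### 6.2. The intermediate frequencies

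**Proposition 11.** *Under (B), $|U_\xi(t)|\le e^{-1.03|\xi|^\sigma}$ for $N\le|\xi|\le\Lambda$.*

*Proof.* Take $\lambda=|\xi|$. Let $\Pi$ project onto the frequencies of modulus in $[\lambda/2,2\lambda]$, and put $W=\Pi U$. Then $\dot W=\Pi X(U)$.

Consider a nonlinear monomial of $\Pi X(U)$ with inputs $\xi_1,\dots,\xi_n$. Then $\sum|\xi_i|\ge\lambda/2$. Call the index $j$ *dominant* if $\sum_{i\ne j}|\xi_i|\le c_1\lambda$. There is at most one dominant index. By the formula for $X_n$ in Section 3, the linear term and the monomials with a dominant index add up exactly to $-i\Pi\operatorname{Op}(L)U$.

If there is no dominant index, the inputs split into two groups, each with $\sum|\xi_i|\ge c_1\lambda$. Indeed, if one input has size at least $c_1\lambda$, take it as the first group. Otherwise, add inputs to the first group until their total size first reaches $c_1\lambda$. By subadditivity and (4.1),
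$$\sum\phi(\xi_i)\ge2(c_1\lambda)^\sigma\ge1.98\lambda^\sigma.$$
By (3.1) and (B), the sum $F_1$ of these monomials satisfies $\|F_1\|_0\le Ce^{-1.98\lambda^\sigma}$.

Therefore
$$\dot W=-i\operatorname{Op}(L)W+F_1+F_2,\qquad F_2=-i[\Pi,\operatorname{Op}(L)]U.$$
The commutator involves only frequencies within $c_1\lambda$ of the spheres of radii $\lambda/2$ and $2\lambda$. There $f=0$. Hence
$$\|e^{Bf(D)}F_2\|_0=\|F_2\|_0\le C\lambda^me^{-(\lambda/3)^\sigma}\le C\lambda^me^{-0.99\lambda^\sigma}.$$
Also $\|W(0)\|_0\le e^{-2\lambda^\sigma}$, because $\sigma<\sigma_0$.

Now apply Proposition 10, using $f(\xi)=1-o(1)$ and $B=0.05\lambda^\sigma$. We obtain
$$|U_\xi(t)|\le e^{o(\lambda^\sigma)}\big(e^{-2\lambda^\sigma}+e^{-1.98\lambda^\sigma}+e^{-1.04\lambda^\sigma}\big)\le e^{-1.03\lambda^\sigma}.\qquad∎$$

### 6.3. The highest frequencies

Write $U=V+W$ with $V=P_{\le\Lambda}U$, and let $P$ project onto $\Lambda<|\xi|\le\Lambda'$. Then
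$$\dot W=P\big(X(V+W)-X(V)\big)+PX(V).$$
In every monomial of $PX(V)$ the inputs satisfy $\sum|\xi_i|>\Lambda$. So either one input has size in $[\Lambda/3,\Lambda]$, or the inputs split into two groups, each of total size at least $\Lambda/3$. Use Proposition 11 in the first case and (B) in the second. Since $1.03\cdot0.99>1.019$, we get
$$\|PX(V)\|_{m/2}\le e^{-1.019\Lambda^\sigma}.$$

We also have $\|W(0)\|_{m/2}\le e^{-2\Lambda^\sigma}$ and $T=\varepsilon\Lambda^\sigma$. Lemma 2, with $V_0=V$ and $V_1=U$, therefore gives $\|W(t)\|_{m/2}\le e^{-1.01\Lambda^\sigma}$. Interpolating with Lemma 4 at $s=1000(\mu_1+d)$,
$$|W|_{\mu_1}\le C\|W\|_0^{0.999}\|W\|_s^{0.001}\le Ce^{-1.008\Lambda^\sigma}.\tag{6.2}$$

### 6.4. Conclusion

By Proposition 5 and (4.2), the modes $|\xi|\le N$ contribute at most $C_*\varepsilon+C\varepsilon^{3/2}$ to $\|U\|_*$. By Proposition 11 and (6.2), the other modes contribute a negligible amount. Hence (B) implies $\|U\|_*\le\frac32C_*\varepsilon$.

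By continuity, every Galerkin solution with $\Lambda'\ge10\Lambda$ exists and satisfies (B) on $[0,T]$.

By Lemma 4, these solutions are bounded by $C\varepsilon$ in $C^1([0,T];H^{s+1})$. By the Arzelà–Ascoli theorem, a subsequence converges in $C([0,T];H^s)$ as $\Lambda'\to\infty$. For $s\ge s_0:=\mu_1+d$, the limit solves (2.1) and obeys the required bound.

Uniqueness follows from Lemma 2 with $P=1$, applied to the difference of two solutions, and a continuity argument.

Finally, (2.2) follows from Proposition 5 for the shells meeting $\{|\xi|\le N\}$. The other shells contribute negligibly, by Lemma 4 with a larger Sobolev index. This proves Theorem 1. ∎

## 7. Applications

### 7.1. The calculus of $\mathcal P^n$

The coefficients of a product of two series are sums of terms
$$a_{p'}\Big(\zeta+\sum k''_i;\mathbf k'\Big)\,b_{p''}(\zeta;\mathbf k'').$$
After enlarging $C_0$, the shifted point lies in the domain of holomorphy of the first factor. Peetre's inequality then gives $\mathcal P^n\mathcal P^{n'}\subset\mathcal P^{n+n'}$.

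Let $\mathcal F\subset\mathcal P^0$ consist of the multiplication operators, that is, the series whose coefficients do not depend on $\zeta$. We identify them with functions. The algebra $\mathcal F$ contains $u$ and $\bar u$, and it has two closure properties.

- It is stable under the action of every $\mathcal P^n$. To see this, evaluate the product at $\zeta=0$.
- It is stable under composition with functions analytic near the value at $U=0$. This follows by majorant series.

### 7.2. The Dirichlet–Neumann operator

**Lemma 12.** *Let $\eta$ be a real function depending linearly on $U$ through Fourier multipliers of polynomial growth. Then $G(\eta)\in\mathcal P^1$.*

*Proof.* Flatten the domain by $y=z+\theta(z)\eta(x)$, where $-h<z<0$ and $\theta=1+z/h$. Here $1/h=0$ if $h=\infty$. With $J=1+\eta/h$, the Dirichlet integral becomes $\int(1+\mathsf Q)\nabla\varphi\cdot\nabla\varphi$, where
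$$1+\mathsf Q=\begin{pmatrix}J\,\mathrm{Id}&-\theta\nabla\eta\\-\theta\nabla\eta^{T}&(1+\theta^2|\nabla\eta|^2)/J\end{pmatrix}.$$
The matrix $\mathsf Q$ is a power series in $\eta$ without constant term. Its Fourier coefficients of degree $p$ are bounded by $C^p\prod\langle k_i\rangle$, uniformly in $z$.

Let $\mathsf e\psi$ be the gradient of the harmonic extension of $\psi$ for $\eta=0$. Let $\Pi$ be the orthogonal projection in $L^2$ onto the closure of the gradients of functions vanishing at $z=0$. Then $\Pi\mathsf e=0$.

The gradient $v$ of the minimizer of the Dirichlet integral satisfies $v-\mathsf e\psi\in\operatorname{ran}\Pi$ and $\Pi(1+\mathsf Q)v=0$. So $v=(1+\Pi\mathsf Q)^{-1}\mathsf e\psi$, and for small $\eta$,
$$G(\eta)=\mathsf e^*\mathsf e+\sum_{j\ge0}\mathsf e^*\mathsf Q(-\Pi\mathsf Q)^j\mathsf e.\tag{7.1}$$

The operators $\mathsf e$, $\mathsf e^*$ and $\Pi$ act separately on each Fourier mode $\zeta$, with fibre $L^2((-h,0);\mathbb C^{d+1})$. We have
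$$\mathsf e(\zeta)=(i\zeta c,c'),\qquad c(z)=\frac{\cosh(\varkappa(z+h))}{\cosh(\varkappa h)},\qquad\varkappa=\sqrt{\zeta\cdot\zeta},$$
with $c=e^{\varkappa z}$ if $h=\infty$. The operator $\mathsf e^*(\zeta)$ is the bilinear pairing with $\mathsf e(-\zeta)$. Both have norm at most $C\langle\zeta\rangle^{1/2}$.

For real $\zeta$ we have $\|\Pi(\zeta)\|\le1$. For $\zeta\ne0$, $\Pi(\zeta)(v',v_{d+1})=(i\zeta\varphi,\partial_z\varphi)$, where $\varphi\in H^1$ vanishes at $0$ and solves
$$\int\partial_z\varphi\,\partial_z\bar\chi+(\zeta\cdot\zeta)\varphi\bar\chi=\int v_{d+1}\partial_z\bar\chi-i(\zeta\cdot v')\bar\chi$$
for all $\chi\in H^1$ vanishing at $0$.

In the complex region $|\operatorname{Re}\zeta|>2(1+|\operatorname{Im}\zeta|)$ we have $\operatorname{Re}(\zeta\cdot\zeta)\ge\frac35|\zeta|^2$. So $\mathsf e$ and $\mathsf e^*$ extend holomorphically to this region with the same bounds. By the Lax–Milgram theorem, $\Pi(\zeta)$ extends as a bounded holomorphic family.

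A coefficient of degree $p$ in (7.1) is a sum of at most $2^p$ products. Each product consists of coefficients of $\mathsf Q$ and of these operators, evaluated at $\zeta$ plus partial sums of the $k_i$. It is therefore holomorphic on $\mathcal O_{\mathbf k}$ if $C_0\ge3$. On $\Gamma\cup\mathcal O_{\mathbf k}$ it is bounded by $C^{p+1}\langle\zeta\rangle\prod\langle k_i\rangle^{3/2}$. Expressing $\eta$ in terms of $U$ only changes the constants $C_0$ and $\mu$. ∎

### 7.3. Verification of (H1) and (H2)

**Water waves.** System (1.1) is $\eta_t=\delta_\psi H$, $\psi_t=-\delta_\eta H$, for Zakharov's Hamiltonian
$$H=\int\tfrac12\psi G(\eta)\psi+\tfrac g2\eta^2+\kappa\big(\sqrt{1+|\nabla\eta|^2}-1\big).$$
Take $\mathcal M=\Gamma\setminus\{0\}$ and set
$$\mathsf D(\xi)=\Big(\frac{|\xi|\tanh(h|\xi|)}{g+\kappa|\xi|^2}\Big)^{1/4},\qquad u=\frac{\mathsf D^{-1}\eta+i\mathsf D\psi}{\sqrt2},$$
with $\mathsf D^{\pm1}(0)=0$. Then $\mathsf D^{\pm1}\in\mathcal P^{\mp1/4}$. The system takes the form (2.1), with
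$$\omega(\xi)=\sqrt{|\xi|\tanh(h|\xi|)\,(g+\kappa|\xi|^2)}.$$
So (H2) holds with $m=3/2$.

By Lemma 12 and §7.1, the functions
$$\mathsf B=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad\mathsf V=\nabla\psi-\mathsf B\nabla\eta$$
belong to $\mathcal F$. So does the Hessian matrix $\mathsf C$ of $p\mapsto\sqrt{1+|p|^2}$ at $p=\nabla\eta$.

We use the shape derivative formula [La]
$$d_\eta\big(G(\eta)\psi\big)[\eta']=-G(\eta)(\mathsf B\eta')-\operatorname{div}(\mathsf V\eta').$$
It also follows from the second equation of (1.1) and the symmetry of the Hessian of $H$. With $G=G(\eta)$, the linearization of (1.1) is then the operator matrix
$$\begin{pmatrix}-G\mathsf B-\operatorname{div}(\mathsf V\,\cdot\,)&G\\ \kappa\operatorname{div}(\mathsf C\nabla\,\cdot\,)-g-\mathsf BG\mathsf B-\mathsf B(\operatorname{div}\mathsf V)&\mathsf BG-\mathsf V\cdot\nabla\end{pmatrix}\in\begin{pmatrix}\mathcal P^1&\mathcal P^1\\\mathcal P^2&\mathcal P^1\end{pmatrix}.$$
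In the variables $(\mathsf D^{-1}\eta,\mathsf D\psi)$, the diagonal entries lie in $\mathcal P^1$ and the off-diagonal entries lie in $\mathcal P^{3/2}$. Passing to $(u,\bar u)$ is conjugation by a constant matrix, which preserves the trace. Since $dX=-iEH''$, hypothesis (H1) holds with $m=3/2$ and $\beta=1/4$.

**Euler–Korteweg.** Put $\eta=\varrho-\bar\varrho$ and use the same complex variable, now with
$$\mathsf D^4=\frac{\bar\varrho|\xi|^2}{\mathcal W''(\bar\varrho)+\kappa(\bar\varrho)|\xi|^2},\qquad\omega^2=\bar\varrho|\xi|^2\big(\mathcal W''(\bar\varrho)+\kappa(\bar\varrho)|\xi|^2\big).$$
Here $\mathsf D^{\pm1}\in\mathcal P^0$. The linearization is a matrix of differential operators of order at most two, with coefficients in $\mathcal F$. Its diagonal entries are $-\operatorname{div}(\,\cdot\,\nabla\psi)$ and $-\nabla\psi\cdot\nabla$, which have order one. So (H1) and (H2) hold with $m=2$ and $\beta=1/2$.

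**Schrödinger.** Here $\mathcal M=\Gamma$ and $\omega=|\xi|^2-\mathsf p(\xi)$. The operator $H''-\omega(D)$ is differential, of order at most two, with coefficients in $\mathcal F$. Its two diagonal entries have the same principal symbol,
$$\sum_{j,l}\big(\partial_{\bar u_{x_j}}\partial_{u_{x_l}}F\big)\,\xi_j\xi_l.$$
So (H1) and (H2) again hold with $m=2$ and $\beta=1/2$.

### 7.4. Nonresonance

The following is a variant of the small divisor estimates of Delort–Szeftel [DS].

**Lemma 13.**

1. *Let $\mathsf q(\rho)=\sqrt{\rho\tanh(h\rho)}$ or $\mathsf q(\rho)=\rho$. For almost every $\mathsf m>0$, the frequencies $\omega(\xi)=\mathsf q(|\xi|)\sqrt{|\xi|^2+\mathsf m}$ on $\Gamma\setminus\{0\}$ satisfy (NR$_n$) for all $n$.*
2. *For almost every $(\mathsf m_j)$, the frequencies $|\xi|^2-\mathsf p(\xi)$ on $\Gamma$ satisfy (NR$_n$) for all integers $n\le M$.*

*Proof.* The interval $[l,l+1]$ contains $O(l^d)$ of the numbers $|\xi|$, $\xi\in\Gamma$. For each integer $l\ge1$, choose $r_l\in[l,l+1]$ at distance at least $cl^{-d}$ from all such numbers. The spheres of radii $r_l$ cut $\mathcal M$ into shells of width at most $2$.

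Fix $\xi_1,\dots,\xi_n$ and signs that do not sum to zero in some shell $\mathcal C$. Put $\mathsf N=2+\max|\xi_i|$ and $S=\sum\pm\,\omega(\xi_i)$. There is a smooth function $\vartheta$ of $|\xi|^2$ that equals $1$ on $\mathcal C$ and $0$ on the other shells, and whose first $n$ derivatives are at most $\mathsf N^C$.

*Case 1.* Restrict $\mathsf m$ to a compact interval in $(0,\infty)$, and put $x_i=(|\xi_i|^2+\mathsf m)^{-1}$. Then
$$\partial_{\mathsf m}^jS=\kappa_j\sum\pm\,\omega(\xi_i)\,x_i^j,$$
with nonzero absolute constants $\kappa_j$.

Regard $\vartheta/\omega$ as a function of $x=(|\xi|^2+\mathsf m)^{-1}$ on the interval spanned by the $x_i$. Its first $n$ derivatives are at most $\mathsf N^C$. By Newton's divided difference formula, its interpolation polynomial $\pi$ at the distinct $x_i$ has degree less than $n$ and coefficients at most $\mathsf N^C$. Hence
$$1\le\Big|\sum\pm\,\omega(\xi_i)\,\pi(x_i)\Big|\le\mathsf N^C\max_{0\le j<n}|\partial_{\mathsf m}^jS|.$$

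The first $n$ derivatives of $S$ are also at most $\mathsf N^C$. So the parameter interval splits into at most $\mathsf N^C$ subintervals, on each of which one derivative of order $j<n$ has modulus at least $\mathsf N^{-C}$.

We use the classical sublevel estimate: if $|S^{(j)}|\ge a$ on an interval and $j\ge1$, then the set $\{|S|\le\epsilon\}$ in that interval has measure at most $C_j(\epsilon/a)^{1/j}$. For large $\tau$ this gives
$$\operatorname{meas}\{\mathsf m:|S|\le\mathsf N^{-\tau}\}\le\mathsf N^{C-\tau/n}.$$
These measures are summable over all tuples and signs when $\tau$ is large. By the Borel–Cantelli lemma, almost every $\mathsf m$ violates $|S|>\mathsf N^{-\tau}$ for only finitely many tuples. Each $S$ vanishes only on a null set. Hence (NR$_n$) holds almost everywhere.

*Case 2.* Here $S$ is affine in the parameters. With $x_i=(1+|\xi_i|^2)^{-1}$,
$$\partial_{\mathsf m_j}S=-\sum\pm\,x_i^{3/2}\,x_i^{j-1}.$$
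Interpolating $x^{-3/2}\vartheta$ in the same way gives $\max_{1\le j\le n}|\partial_{\mathsf m_j}S|\ge\mathsf N^{-C}$. So $|S|\le\mathsf N^{-\tau}$ has probability at most $\mathsf N^{C-\tau}$, and we conclude as before. ∎

**Proof of Theorems A, B and C.** Hypotheses (H1) and (H2) were checked in §7.3. Up to a constant factor, the frequencies in Theorems A and C are those of Lemma 13(1), with $\mathsf m=g/\kappa$ and $\mathsf m=\mathcal W''(\bar\varrho)/\kappa(\bar\varrho)$ respectively. The frequencies in Theorem B are those of Lemma 13(2). So Theorem 1 applies in all three cases.

In Theorems A and C, passing from $(\eta,\psi)$ to $u$ multiplies the Gevrey norm by at most a constant, after halving $\rho_0$. This constant is absorbed by applying Theorem 1 with $r+1$ in place of $r$. ∎
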